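\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{pp}[thm]{}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bG}{\mathbf G}
\newcommand{\bE}{\mathbf E}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\bU}{\mathbf U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ff}{\mathfrak f}
\newcommand{\wt}{\widetilde}
\newcommand{\ls}[1]{(\!(#1)\!)}

\title{The Hasse principle for groups of type $E$ over function fields of real surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be the function field of a real algebraic surface. We prove that a torsor under a simply connected $k$-group of type $E_6$, $E_7$, or $E_8$ is trivial as soon as it is trivial over every real closure of $k$. For these fields and types, this establishes the Hasse Principle Conjecture II of Colliot-Th\'el\`ene and Scheiderer, with no restriction on the Tits algebras and with outer forms included. The arguments used over number fields prescribe data independently at each real place, which is impossible on a surface. We replace them by an approximation theorem for sections of a complex flag bundle over the real locus. Such sections are built along the curves of bad reduction by Bruhat--Tits theory, near the points of these curves by the theory of loop torsors, and over the rest of the surface by topology, and are then approximated by algebraic ones.
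\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a semisimple, simply connected group $G$ over a number field, the theorem of Kneser, Harder, and Chernousov says that $G$-torsors are determined by their restrictions to the real places. The Hasse Principle Conjecture II of Colliot-Th\'el\`ene and Scheiderer (see \cite{CT96}, \cite{Sch96}, \cite{BP98}) predicts that the same holds over every perfect field $k$ with $\mathrm{cd}(k(\sqrt{-1}))\le 2$: the map
\begin{equation}\label{eq:HP}
H^1(k,G)\longrightarrow \prod_v H^1(k_v,G)
\end{equation}
should be injective, where $k_v$ runs over the real closures of $k$. When $k$ has no orderings, this is Serre's Conjecture II.

The basic geometric examples of such fields are the function fields of real surfaces, for instance, $\R(x,y)$. For complex surfaces, Serre's conjecture is a theorem, completed by de Jong--He--Starr \cite{dJHS11}. We prove its real counterpart in types $E_6$, $E_7$, and $E_8$.

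\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $k$ be a finitely generated extension of $\R$ of transcendence degree $2$. For every simply connected $k$-group $G$ of type $E_6$, $E_7$, or $E_8$, the map \eqref{eq:HP} is injective.
\end{thm}

The proof also covers the trialitarian groups of type $D_4$ that are quasi-split over $k(\sqrt{-1})$. It does not reach the other trialitarian groups (see Remark \ref{rem:D4}), and these are the only absolutely almost simple groups over $k$ that Theorem \ref{thm:main} leaves out. In types $E_6$ and $E_8$, we obtain a classification of the groups themselves.

\begin{cor}\label{cor:intro}
For $k$ as in Theorem \ref{thm:intro} and an adjoint $k$-group $G$ of type $E_6$ or $E_8$ with fundamental group $\mu$, the map $H^1(k,G)\to H^2(k,\mu)\times\prod_vH^1(k_v,G)$ is injective.
\end{cor}

\begin{pp}\textbf{Earlier results and the source of the difficulty.}
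The following cases of the conjecture are the closest to Theorem \ref{thm:intro}.
\begin{enumerate}[label=(\alph*)]
\item Number fields were treated by Kneser, Harder, and Chernousov, see \cite[Chapter 6]{PR94}.
\item Fields with $\mathrm{cd}(k(\sqrt{-1}))\le1$ were treated by Scheiderer \cite{Sch96}, after work of Colliot-Th\'el\`ene \cite{CT96} on function fields of real curves.
\item Classical groups and groups of types $G_2$ and $F_4$ were treated by Bayer-Fluckiger--Parimala \cite{BP98}.
\item Quasi-split groups of types ${}^{3,6}D_4$, $E_6$, and $E_7$ were treated by Chernousov \cite{Che03}, via the Rost invariant.
\end{enumerate}
The proofs in (a) reduce a locally trivial torsor to a \emph{locally trivial} torsor under a smaller group. To keep local triviality, they approximate independent choices made at the real places. On a surface, the orderings are far from independent: no element of $\R(x,y)$ is generically negative on one quadrant and generically positive on the other three. In (c), this problem is absorbed by Witt groups and by explicit invariants, for which we have no substitute in type $E$. We confront it directly, using the geometry of the surface.
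\end{pp}

\begin{pp}\textbf{Descent from $k(\sqrt{-1})$.}
Over $K=k(\sqrt{-1})$, a $G$-torsor $E$ is trivial and $G$ has a rather small parabolic subgroup $P$. As in earlier work on quadratic descent (see \cite{Gil01}, \cite{Che03}), we intersect $P$ with its conjugate to get a $k$-subgroup $L\subset G$. The quotient $E/L$ is open in the Weil restriction of the flag variety $E_K/P$, so it has many $k$-points. In \S\ref{sec:levi}, we show that it is enough to find one whose fiber in $E$ is locally trivial.

Geometrically, we need an algebraic section of a bundle of complex flag varieties that lies, above almost every real point of the surface, in one prescribed open orbit of a real group. Theorem \ref{thm:reduction} provides such a section, by an argument that is uniform in the type of $G$.
\end{pp}

\begin{pp}\textbf{Curves, points, and the open part.}
Away from a divisor $D$, the prescribed orbits form a fiber bundle with connected, simply connected fibers, so continuous sections are easy to find. Along $D$ the orbits degenerate, and the condition imposed by an irreducible component $C$ of $D$ ties together distant real points of $C$. We therefore first trivialize $E$ over the completion of $k$ along $C$ (\S\ref{sec:curve}). We then match these trivializations with trivializations near the real points of $D$ (\S\ref{sec:points}), and only afterwards use topology and the Stone--Weierstrass theorem (\S\ref{sec:approx}).

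The division into curves, points, and branches is that of field patching \cite{HHK09}, and the use of loop torsors at the points follows Gille--Parimala \cite{GPa23}. The last step is a two-dimensional relative of the tight approximation of Benoist--Wittenberg \cite{BW21}.
\end{pp}

\begin{pp}\label{pp:conv}\textbf{Notation and conventions.}
All fields have characteristic $0$. A \emph{surface field} is a finitely generated extension of $\R$ of transcendence degree $2$. A torsor over a field is \emph{locally trivial} if it has a point over every real closure, and a group \emph{satisfies the Hasse principle} if its locally trivial torsors are trivial. Reductive groups are connected. We number simple roots as in Bourbaki, and the \emph{type} of a parabolic is the set of simple roots that are not roots of its Levi. For the standard facts of real algebraic geometry (Nash germs, the Artin--Lang theorem, the \L ojasiewicz inequality), see \cite{BCR98}. We use the following theorems throughout.
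\begin{enumerate}[label=(\roman*)]
\item\label{S} If $\mathrm{cd}(F(\sqrt{-1}))\le1$, then a homogeneous space of a connected linear $F$-group that has a point over every real closure of $F$ has an $F$-point \cite{Sch96}.
\item\label{BP} Over a surface field, simply connected groups of classical type (trialitarian $D_4$ excluded) and groups of types $G_2$ and $F_4$ satisfy the Hasse principle \cite{BP98}.
\item\label{dJHS} Over the function field of a complex surface, all torsors under semisimple, simply connected groups are trivial \cite{dJHS11}.
\item\label{BT} For an absolutely almost simple, simply connected $F$-group $G$, let $G(F)^+$ be the subgroup generated by the unipotent elements of $G(F)$. It contains the $F$-points of every split subtorus. If $G$ is isotropic, then $G(F)^+$ is generated by the $F$-points of the unipotent radicals of any two opposite proper $F$-parabolics \cite[\S6]{BT73}.
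\end{enumerate}
By Shapiro's lemma, the Hasse principle passes to products and to restrictions of scalars. Until \S\ref{sec:final}, the letter $k$ denotes a surface field that does not contain $i=\sqrt{-1}$, we set $K=k(i)$, and $\sigma$ is the generator of $\mathrm{Gal}(K/k)$.
\end{pp}

\section{Reducing to a twisted Levi subgroup}\label{sec:levi}

We choose the subgroup $L$ and show in Proposition \ref{prop:levi} that locally trivial $L$-torsors induce trivial $G$-torsors. This is the only part of the argument in which the type of $G$ matters.

\begin{pp}\label{pp:J}\textbf{The choice of a parabolic.}
Let $G$ be a simply connected $k$-group that is either of type $E_6$, $E_7$, or $E_8$, or is of type $D_4$ and quasi-split over $K$. Let $\alpha$ be the simple root $\alpha_2$, $\alpha_1$, $\alpha_8$, or $\alpha_2$, respectively, and let $J$ consist of $\alpha$ and its neighbors in the Dynkin diagram. Both $\alpha$ and $J$ are stable under all the automorphisms of the diagram.
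\end{pp}

\begin{lem}\label{lem:P}
There is a parabolic $P\subset G_K$ of type $J$ that is opposite to $\sigma(P)$.
\end{lem}

\begin{proof}
It suffices to find some $K$-parabolic of type $J$. Indeed, the restriction of scalars of the variety of such parabolics is then $k$-rational and, by the stability of $J$, being opposite to the conjugate is a nonempty open condition on it.

In type $D_4$ the group $G_K$ is quasi-split, and in type $E_8$ it is split by \S\ref{pp:conv}~\ref{dJHS}. In types $E_6$ and $E_7$, we use the fact that period equals index over the finite extensions of $K$ \cite{dJ04}. By \cite[Theorem 2.1]{CTGP04}, this forces all the factors of the semisimple anisotropic kernel of $G_K$ to be of type $A$. According to \cite{Tit66}, this kernel is then either trivial, or of type $3A_1\subset E_7$ on the nodes $\alpha_2,\alpha_5,\alpha_7$, or is one of the following in $E_6$:
\[
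2A_2\ \text{ on }\ \alpha_1,\alpha_3,\alpha_5,\alpha_6;\qquad A_3\ \text{ on }\ \alpha_3,\alpha_4,\alpha_5;\qquad A_5.
\]
Only the last two meet $J$. The kernel $A_5$ means the Tits index ${}^2E_{6,1}^{35}$, which does not occur in cohomological dimension $\le2$, see \cite[Proposition 5.8]{Ces26}. For the kernel $A_3$, the connected center of the minimal Levi acts on $\mathrm{Lie}(G_K)$, and the weight space of the restriction of $\alpha_2$ is defined over $K$. It is the $6$-dimensional representation of $A_3=D_3$, so the kernel is the spin group of a $6$-dimensional quadratic form. Since $K$ is a $C_2$ field, this form is isotropic, a contradiction.
\end{proof}

The Levi subgroup $P\cap\sigma(P)$ descends to a $k$-subgroup $L\subset G$. In the same way, the parabolics containing $P$ of types $\{\alpha\}$ and $J\setminus\{\alpha\}$ give reductive $k$-subgroups $L^\alpha$ and $L_\alpha$ containing $L$. The derived group $H$ of $L^\alpha$ is simply connected. In the four cases of \S\ref{pp:J}, its type is $A_5$, $D_6$, $E_7$, and $3A_1$, respectively.

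\begin{prop}\label{prop:levi}
If $H$ satisfies the Hasse principle, then every locally trivial $L$-torsor induces a trivial $G$-torsor.
\end{prop}

\begin{proof}
Since $J$ contains the neighbors of $\alpha$, the root $\alpha$ is orthogonal to the roots of $L$. Thus, the derived group of $L_\alpha$ is $G_\alpha\times[L,L]$, where $G_\alpha$ is a simply connected $k$-group of type $A_1$ normalized by $L$. The torus $T=G_\alpha\cap L$ is geometrically the image of $\alpha^\vee$, so it is central in $L$. The group $L'=H\cap L$ is geometrically the kernel of the fundamental weight $\omega_\alpha\colon L\to\mathbb G_m$. Since $\langle\omega_\alpha,\alpha^\vee\rangle=1$, we have
\[
L=T\times L'.
\]
A locally trivial $L$-torsor is therefore given by a cocycle $ab$, where $a$ and $b$ are locally trivial cocycles of $T$ and $L'$. By assumption, $b$ is trivial in $H$, so also in $G$. Twisting by $b$ gives $T\subset{}_bG_\alpha\subset{}_bG$, and $a$ is trivial in ${}_bG_\alpha$ by \S\ref{pp:conv}~\ref{BP}. The twisting bijection $H^1(k,{}_bG)\to H^1(k,G)$ sends $[a]$ to $[ab]$ and the trivial class to $[b]$, so $[ab]=[b]=1$.
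\end{proof}

\section{Trivializing the torsor along a real curve}\label{sec:curve}

The completion of $k$ along a curve has a residue field to which Scheiderer's theorem applies. We combine this with Bruhat--Tits theory to prove the Hasse principle over the completion.

\begin{pp}\label{pp:building}\textbf{Unramified descent.}
Let $F=\kappa\ls t$, let $G$ be an absolutely almost simple, simply connected $F$-group, and let $\mathcal B$ be its building over the maximal unramified extension $F^{\mathrm{nr}}$. It is a simplicial complex, unchanged by completing $F^{\mathrm{nr}}$, on which $G(F^{\mathrm{nr}})$ acts preserving the types of vertices. The \emph{type} of a simplex is the set of the types of its vertices, and a simplex is \emph{$\kappa$-stable} if $\mathrm{Gal}(\overline\kappa/\kappa)$ preserves it. We recall the following from \cite[\S5]{BrT84} and \cite[\S3]{BrT87}.
\begin{enumerate}[label=(\alph*)]
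\item\label{b1} The group $G(F)$ permutes the maximal $\kappa$-stable simplices transitively. Hence it is also transitive on the $\kappa$-stable simplices of any given type.
\item\label{b2} The stabilizer in $G(F^{\mathrm{nr}})$ of a $\kappa$-stable simplex $\ff$ is a parahoric subgroup. Its reductive quotient $M_\ff$ is a $\kappa$-group, and the Galois cohomology set of the stabilizer is $H^1(\kappa,M_\ff)$.
\item\label{b3} The simplices containing $\ff$ correspond to the parabolics of $(M_\ff)_{\overline\kappa}$, compatibly with types and with the Galois action.
\end{enumerate}
\end{pp}

\begin{prop}\label{prop:curve}
In \S\ref{pp:building}, if $\mathrm{cd}(\kappa(\sqrt{-1}))\le1$, then $G$ satisfies the Hasse principle over $F$.
\end{prop}

\begin{proof}
Let $E$ be a locally trivial $G$-torsor. By \S\ref{pp:conv}~\ref{S}, it has points over $F^{\mathrm{nr}}$ and over $F_v=\kappa_v\ls t$ for every real closure $\kappa_v$ of $\kappa$. The building of the twisted group $\mathrm{Aut}_G(E)$ is
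\[
\mathcal B'=E(F^{\mathrm{nr}})\times^{G(F^{\mathrm{nr}})}\mathcal B.
\]
The two buildings have the same Galois set of vertex types, and an $F_v$-point of $E$ gives a type-preserving, $\mathrm{Gal}(\overline\kappa/\kappa_v)$-equivariant isomorphism between them.

Choose maximal $\kappa$-stable simplices $\ff\subset\mathcal B$ and $\ff'\subset\mathcal B'$, and let $I$ and $I'$ be their types. By \ref{b1} over $F_v$, all the maximal $\kappa_v$-stable simplices of $\mathcal B$ and $\mathcal B'$ have the same type, which then contains $I\cup I'$. Thus, for every $v$, the simplex $\ff$ is a face of a $\kappa_v$-stable simplex of type $I\cup I'$. By \ref{b3}, the simplices of this type that contain $\ff$ form a projective homogeneous $\kappa$-variety under $M_\ff$, and this variety has a $\kappa$-point by \S\ref{pp:conv}~\ref{S}. The maximality of $\ff$ gives $I'\subset I$ and, by symmetry, $I=I'$.

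Consequently, the $e\in E(F^{\mathrm{nr}})$ that carry $\ff$ to $\ff'$ form a Galois-stable torsor under the stabilizer of $\ff$. The associated $M_\ff$-torsor is trivial over each $\kappa_v$ by \ref{b1}, so it is trivial by \S\ref{pp:conv}~\ref{S}. By \ref{b2}, some such $e$ lies in $E(F)$.
\end{proof}

\section{Matching the trivializations along curves with those near points}\label{sec:points}

In this section and the next, we fix
\begin{itemize}
\item an absolutely almost simple, simply connected $k$-group $G$ of any type;
\item a proper parabolic $P\subset G_K$ opposite to $\sigma(P)$, and the $k$-descent $L$ of $P\cap\sigma(P)$;
\item a locally trivial $G$-torsor $E$, and a point $x_0\in E(K)$ supplied by \S\ref{pp:conv}~\ref{dJHS}.
\end{itemize}
Our goal here is Corollary \ref{cor:x}, which improves $x_0$ to a $K$-point that agrees with its conjugate along all the real curves of bad reduction and has controlled singularities.

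\begin{pp}\label{pp:cover}\textbf{Constant descent data.}
Let $(\bG,\bL)$ be the split real form of the pair $(G,L)$, and let $\bE$ be the trivial right $\bG$-torsor. The triple $(G,L,E)$ amounts to a torsor over $k$ under the linear algebraic $\R$-group
\[
\widehat\bG=\bG\rtimes\mathrm{Aut}(\bG,\bL).
\]
Every such torsor reduces to a finite $\R$-subgroup of $\widehat\bG$, see \cite{CGR08} and \cite{LA17}. From now on, we view $\bG$, $\bL$, and $\bE$ as complex varieties. We obtain a finite Galois extension $\wt k/k$ containing $K$, with group $\Gamma$, and compatible semilinear actions of $\Gamma$ on $\bG$, $\bL$, and $\bE$ such that
\[
G(F)=\bG(F\otimes_k\wt k)^\Gamma\quad\text{and}\quad E(F)=\bE(F\otimes_k\wt k)^\Gamma\quad\text{for every $k$-algebra }F.
\]
The parabolic $P$ corresponds to one of the finitely many parabolics $\bP\subset\bG$ with Levi $\bL$. The subgroup $\Gamma_0=\mathrm{Gal}(\wt k/K)$ acts holomorphically and preserves $\bP$. The other elements of $\Gamma$ act antiholomorphically and send $\bP$ to its opposite.

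Let $S$ be a smooth, projective real surface with function field $k$, and let $\wt S$ be its normalization in $\wt k$, a complex surface. After blowing up $S$, we choose a strict normal crossings divisor $D\subset S$ outside of which $\wt S\to S$ is \'etale and $x_0\colon\wt S\dashrightarrow\bE$ is regular. We set $X=S(\R)$ and let $\wt X\subset\wt S(\C)$ be its preimage, a compact set with $\wt X/\Gamma_0=X$. The $K$-points of $G$ and $E$ are the $\Gamma_0$-equivariant rational maps from $\wt S$ to $\bG$ and $\bE$, and the $k$-points are the $\Gamma$-equivariant ones. When we say that such a map is regular, or has a certain value, \emph{over} a subset of $X$, we refer to the preimage of that subset in $\wt X$.

A point $s\in\wt X$ that is not over $D$ is fixed by a unique $\tau_s\in\Gamma\setminus\Gamma_0$, an involution that is locally constant in $s$. The fixed set $\bE(\C)^{\tau_s}$ consists of the real points of the corresponding fiber of $E$. It is nonempty, because $E$ is locally trivial and every point of $X$ is the center of an ordering of $k$.

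We let $\cR\subset k$ be the ring of the functions that are regular at all the points of $X$. By taking sums of squares, the real locus of any closed subscheme of $S$ is the zero set of an element of $\cR$.
\end{pp}

\begin{pp}\label{pp:parahoric}\textbf{Congruences.}
Let $F\supset k$ be a complete discretely valued field whose valuation is trivial on $\R$, let $\kappa$ be its residue field, and let $\wt\cO$ be the integral closure of its valuation ring in $F\otimes_k\wt k$. We set $G(F)_0=\bG(\wt\cO)^\Gamma$ and let $G(F)_1\lhd G(F)_0$ be the kernel of the reduction modulo the Jacobson radical. Both are open in $G(F)$. For $e,e'\in E(F)$, we write
\[
e\equiv e'\quad\text{if}\quad e'\in e\,G(F)_1.
\]
Finite groups have no higher cohomology with values in $\mathbb Q$-vector spaces, so successive approximation gives
\[
G(F)_0/G(F)_1=M_F(\kappa),
\]
where $M_F$ is a $\kappa$-form of the subgroup of $\bG$ fixed by an inertia group. Inertia is cyclic and $\bG$ is simply connected, so $M_F$ is connected and reductive \cite[Theorem 8.1]{Ste68}.

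By tame descent \cite{Pra20}, the group $G(F)_0$ is the stabilizer of a point of the building of $G$ over $F$. It follows that
\begin{equation}\label{eq:plus}
G(F)=G(F)^+\,G(F)_0.
\end{equation}
Indeed, if $G_F$ is anisotropic, then the building is a point. Otherwise, the right side is an unbounded subgroup that contains an Iwahori subgroup. In an irreducible affine Tits system, the only such subgroup is the whole group.
\end{pp}

\begin{pp}\label{pp:local}\textbf{Points and branches.}
A component $C$ of $D$ is \emph{real} if it has a real point, and $k_C$ then denotes the completion of $k$ along $C$. For $p\in X$, let $\cO_p$ be the Henselization of $\cO_{S,p}$, that is, the ring of Nash germs at $p$, and let $k_p$ be its fraction field.

Suppose that $p\in D$. We choose parameters $t_1,t_2$ at $p$ such that $D$ is cut out either by $f=t_2$ or by $f=t_1t_2$. In the second case, $p$ is a \emph{crossing}. Each component $C$ through $p$ defines a valuation of $k_p$, a \emph{branch} $b$ at $p$, and the completion $k_b$ contains both $k_p$ and $k_C$. We let $\mathfrak o_j\subset\cO_p$ be the Henselization of $\R[t_j]$ at the origin, so that $\mathrm{Frac}(\mathfrak o_1)\subset k_p$ is a coefficient field for the branch $t_2=0$.

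By Abhyankar's lemma, for some $m$, our cover is split over $\cO_p[1/f]$ by adjoining $i$ and $t_2^{1/m}$, and also $t_1^{1/m}$ if $p$ is a crossing. Let $\Pi$ be the Galois group of this Kummer cover. It acts on $\bG$ and $\bE$ through $\Gamma$, and we may use it in place of $\Gamma$ to describe $G$ and $E$ over $k_p$, as well as the subgroups of \S\ref{pp:parahoric} over $k_b$.

A $k_p$-point of $G$ or $E$ is \emph{admissible} if it is regular over all the points of $X\setminus D$ near $p$. The admissible points of $G$ form a subgroup $G(k_p)^{\mathrm{adm}}$.
\end{pp}

We will need to approximate functions without creating poles along new real curves. For $g\in k_p$ and $N\to\infty$, the functions
\begin{equation}\label{eq:trick}
g/(1+f^{2N}g^2)
\end{equation}
converge to $g$ at each branch at $p$. Writing $g$ as a ratio of coprime elements shows that they are regular at the points of $X\setminus D$ near $p$. Similarly, for $g\in k$ and an $f\in\cR$ with zero set $D(\R)$, the functions \eqref{eq:trick} converge to $g$ in each $k_C$ and are regular at all but finitely many points of $X\setminus D$.

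\begin{lem}\label{lem:point}
For every $p\in X$, the torsor $E$ has an admissible $k_p$-point.
\end{lem}

\begin{proof}
If $p\notin D$, then a point of $\bE(\C)^{\tau_s}$ for an $s$ above $p$ gives one. Suppose that $p\in D$. By \S\ref{pp:local}, the $\widehat\bG$-torsors over $\cO_p[1/f]$ that correspond to $(G,L,E)$ and to $(G,L,G)$ come from loop torsors over $\R[t_1^{\pm1},t_2^{\pm1}]$. They become isomorphic over $\R\ls{t_1}\ls{t_2}$: this field contains $k_C$ for $C=\{t_2=0\}$, and $E(k_C)\neq\emptyset$ by Proposition \ref{prop:curve}.

The acyclicity theorem of Gille--Pianzola \cite[Theorem 8.1]{GP13} says that loop torsors under a linear algebraic group in characteristic $0$ are isomorphic over the Laurent polynomial ring whenever they are isomorphic over the field of iterated Laurent series. Thus, the loop model of $E$ has a section over $\R[t_1^{\pm1},t_2^{\pm1}]$. If $p$ is not a crossing, then this model is defined over $\R[t_2^{\pm1}]$ and we specialize the section at $t_1=1$. In both cases, we get a section over $\cO_p[1/f]$.
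\end{proof}

\begin{lem}\label{lem:factor}
Let $p$ be a real point of $D$.
\begin{enumerate}[label=\upshape(\alph*)]
\item\label{f1} The closure of $G(k_p)^{\mathrm{adm}}$ in $\prod_bG(k_b)$ contains $\prod_bG(k_b)^+$, where $b$ runs over the branches at $p$.
\item\label{f2} If $p$ is not a crossing and $b$ is its branch, then $G(k_b)=G(k_p)^{\mathrm{adm}}\,G(k_b)_1$.
\end{enumerate}
\end{lem}

\begin{proof}
In \ref{f1}, we may assume that $G$ has a proper parabolic over some $k_b$. It gives a $\Pi$-equivariant point of a projective variety of parabolics of $\bG$ over the Kummer extension of $k_b$. By specializing first along the branch and then at the origin, we get a $\Pi$-stable proper parabolic of $\bG$. Since $\Pi$ is finite, this parabolic has a $\Pi$-stable Levi, and hence a $\Pi$-stable opposite. Thus, $G$ has opposite proper parabolics over $\cO_p[1/f]$.

Let $V^\pm$ be their unipotent radicals, which we identify with their Lie algebras via the exponential. Weak approximation in $k_p$ and \eqref{eq:trick}, applied to the coefficients with respect to generators of these Lie algebras, show that the admissible points of $V^\pm$ are dense in $\prod_bV^\pm(k_b)$. We conclude by \S\ref{pp:conv}~\ref{BT}.

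In \ref{f2}, we have $\Pi=\mu_m(\C)\rtimes\mathrm{Gal}(\C/\R)$. The subgroup of $\bG$ fixed by $\mu_m(\C)$ descends to a reductive $\R$-group $M$, whose base change to $\cO_p[1/f]$ is a subgroup of $G$. With $\kappa=\mathrm{Frac}(\mathfrak o_1)$, we have $G(k_b)_0=M(\kappa)\,G(k_b)_1$. Let $Q\subset M$ be a minimal real parabolic and let $A\subset Q$ be a maximal split torus. The Iwasawa decomposition reads
\[
M(\kappa)=R_u(Q)(\kappa)\,A(\kappa)\,M(\mathfrak o_1).
\]
The first two factors lie in $G(k_b)^+$ by \S\ref{pp:conv}~\ref{BT}, so \eqref{eq:plus} gives $G(k_b)=G(k_b)^+M(\mathfrak o_1)\,G(k_b)_1$. The elements of $M(\mathfrak o_1)$ are admissible and normalize the open subgroup $G(k_b)_1$, so \ref{f2} follows from \ref{f1}.
\end{proof}

\begin{prop}\label{prop:match}
There are points $e_C\in E(k_C)$ for the real components $C$ of $D$, and admissible points $e_p\in E(k_p)$ for $p\in X$, such that $e_p\equiv e_C$ in $E(k_b)$ whenever $b$ is the branch of $C$ at $p$.
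\end{prop}

\begin{proof}
We start with any $e_C$ and $e_p$ supplied by Proposition \ref{prop:curve} and Lemma \ref{lem:point}, and first treat the finitely many crossings. By \eqref{eq:plus} and Lemma \ref{lem:factor}~\ref{f1}, we may multiply $e_p$ by an admissible element to arrange that $e_p^{-1}e_C\in G(k_b)_0$ for both branches $b$ at a crossing $p$. The reduction $m_b$ of $e_p^{-1}e_C$ is then a point of the connected $\R(C)$-group $M_{k_C}$ over the Henselization of $\R(C)$ at $p$.

Connected linear groups over function fields of real curves satisfy weak approximation \cite{CT96}. Thus, for each $C$, some element of $M_{k_C}(\R(C))$ is close to $m_b^{-1}$ at all the crossings on $C$. We lift it to $G(k_C)_0$ and multiply $e_C$ by the lift. After this, all the $m_b$ are close to $1$. This means that, at a crossing $p$, the two reductions are elements
\[
m_j\in\bG\bigl(\mathfrak o_j[i,t_j^{1/m}]\bigr)^\Pi\quad\text{with}\quad m_j\equiv1\bmod t_j^{1/m},\qquad j=1,2.
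\]
Through $\mathfrak o_j\subset\cO_p$, each $m_j$ is an admissible element of $G(k_p)$. It reduces to itself on its own branch and to $1$ on the other. Replacing $e_p$ by $e_pm_1m_2$ therefore gives both congruences at $p$.

We now keep the $e_C$ fixed, and adjust $e_p$ at every other real point of $D$ by Lemma \ref{lem:factor}~\ref{f2}.
\end{proof}

A point over $k_p(i)$ of an affine $K$-variety twisted by our descent data, such as $G_K$, is a \emph{germ with an isolated singularity} if it is regular over a punctured neighborhood of $p$ in $X$. This includes regularity over the points of $D$ other than $p$.

\begin{cor}\label{cor:x}
There are an $x\in E(K)$ and a finite set $\Sigma\subset X$ such that, with $z=x^{-1}\sigma(x)\in G(K)$,
\begin{enumerate}[label=\upshape(\alph*)]
\item $x$ is regular over $X\setminus(D\cup\Sigma)$;
\item $z$ is regular over $X\setminus\Sigma$ and equals $1$ over $D(\R)\setminus\Sigma$;
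\item for each $p\in\Sigma$, there is a germ $h_p\in G(k_p(i))$ with an isolated singularity that satisfies $z\,\sigma(h_p)=h_p$ and equals $1$ over the points of $D(\R)\setminus\{p\}$ near $p$.
\end{enumerate}
\end{cor}

\begin{proof}
The fields $k_C(i)$ have cohomological dimension $\le2$ and $G$ is isotropic over them. Hence $G(k_C(i))=G(k_C(i))^+$ by the solution of the Kneser--Tits problem over such fields, see \cite[Theorem 1.1]{Ces26}, which completes \cite[th\'eor\`eme 8.6]{Gil09}. Thus, each $x_0^{-1}e_C$ is a product of points of the unipotent radicals of $P$ and $\sigma(P)$, and we may use a word of the same shape for all $C$.

We approximate the factors simultaneously by $K$-points, using the global form of \eqref{eq:trick}. This gives an $x\in E(K)$ that is regular over all but finitely many points of $X\setminus D$ and satisfies $x\equiv e_C$ in $E(k_C(i))$ for every real $C$. Since $\sigma(e_C)=e_C$, we have $z\in G(k_C(i))_1$, so (a) and (b) hold for some finite $\Sigma$. For (c), we set $h_p=x^{-1}e_p$. It is regular over $X\setminus D$ near $p$, except perhaps over $p$, and it lies in $G(k_b(i))_1$ for each branch $b$ at $p$.
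\end{proof}

\section{From continuous sections to algebraic ones}\label{sec:approx}

We keep the $x$, $z$, $\Sigma$, and $h_p$ of Corollary \ref{cor:x}. Let $\bU$ be the unipotent radical of the parabolic opposite to $\bP$ and containing $\bL$, and let $\fu$ be its Lie algebra. We will find the desired point of $E/L$ in the form $x\exp(\nu)P$, where $\nu$ is a $\Gamma_0$-equivariant rational map to $\fu$.

Let $\wt\cR$ be the integral closure of $\cR$ in $\wt k$, and consider the finitely generated $\cR$-module
\[
\cN=(\fu\otimes_\C\wt\cR)^{\Gamma_0}.
\]
By the Chinese remainder theorem and averaging, the evaluation at any $s\in\wt X$ maps $\cN$ onto the subspace of $\fu$ fixed by the stabilizer of $s$ in $\Gamma_0$. If $s$ is not over $D$, this subspace is all of $\fu$.

\begin{pp}\label{pp:good}\textbf{Good elements.}
Let $s\in\wt X$ be a point that is not over $\Sigma$. We call $g\in\bG(\C)$, or its coset $g\bP$, \emph{good at $s$} if, for every involution $\tau\in\Gamma\setminus\Gamma_0$ that fixes $s$, there is an $h\in g\bP(\C)$ with
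\[
z(s)\,\tau(h)=h.
\]
If $s$ is not over $D$, this says that $x(s)g\bP$ meets $\bE(\C)^{\tau_s}$. If $s$ is over $D$, then $1$ is good at $s$.

Goodness is an open condition on the pair $(s,g)$. To see this, note that the points near $s$ are fixed only by elements that fix $s$, so we may work with a single $\tau$. Since $\bP$ and $\tau(\bP)$ are opposite, we have $\mathrm{Lie}(\bG)=\mathrm{Lie}(\bG)^\tau+\mathrm{Lie}(\bP)$, so $\bG(\C)^\tau\,\bP(\C)$ is a neighborhood of $1$. Let $(s',g')$ be near a good pair $(s,g)$, with $\tau(s')=s'$, and choose $h'\in g'\bP(\C)$ near $h$. Then $w=h'^{-1}z(s')\tau(h')$ is near $1$ and satisfies $\tau(w)=w^{-1}$. We write $w^{-1/2}=rq$ with $\tau(r)=r$ and $q\in\bP(\C)$. Then $w=q^{-1}\tau(q)$, so $h'q^{-1}$ has the required property.
\end{pp}

\begin{prop}\label{prop:continuous}
After enlarging the finite set $\Sigma$, there is a continuous, $\Gamma_0$-equivariant map $\nu$ to $\fu$, defined over $X\setminus\Sigma$, such that $\exp(\nu(s))$ is good at every $s$ and such that $\nu$ is a germ with an isolated singularity near each $p\in\Sigma$.
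\end{prop}

\begin{proof}
We first work near a point $p\in\Sigma$. Choose $\varphi\in\cR$ with zero set $D(\R)\cup\Sigma$ and generators $n_1,\dots,n_r$ of $\cN$. For $c\in\R^r$, set
\[
g_c=h_p\cdot\exp\bigl(\varphi\textstyle\sum_jc_jn_j\bigr).
\]
For a fixed $s$ over a point near $p$ with $\varphi(s)\ne0$, the condition $g_c(s)\notin\bU\bP$ puts $\varphi(s)\sum_jc_jn_j(s)$ in a proper complex subvariety of $\fu$, so it has real codimension $\ge2$ in $c$. The semialgebraic set of such pairs $(s,c)$ therefore has dimension $\le r$, and its fiber over a general $c$ is finite. We fix such a $c$. Since $g_c=1$ over $D$, we get that $g_c$ takes values in the big cell $\bU\bP$ over a punctured neighborhood of $p$.

The logarithm $\nu_p$ of the $\bU$-component of $g_c$ is then a germ with an isolated singularity that vanishes over $D$. The factor $h_p^{-1}g_c$ tends to $1$ at $p$, so near $p$ it lies in $\bG(\C)^\tau\,\bP(\C)$ for every involution $\tau\in\Gamma\setminus\Gamma_0$. Since $z\,\sigma(h_p)=h_p$, it follows that $\exp(\nu_p)$ is good over a punctured neighborhood of $p$.

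Next, we extend along $D$. Choose small disjoint closed discs $B_p$ around the points of $\Sigma$ and smooth cutoff functions $\chi_p$ that equal $1$ near $B_p$ and have slightly larger, disjoint supports. The map $\sum_p\chi_p\nu_p$ vanishes over $D$ and agrees with $\nu_p$ over $B_p$. By the openness in \S\ref{pp:good}, its exponential is good over $W\setminus\Sigma$ for some open neighborhood $W$ of $D(\R)\cup\bigcup_pB_p$.

It remains to extend over the rest of $X$. Let $X'$ be a compact subsurface with boundary that is disjoint from $D(\R)\cup\bigcup_pB_p$ and contains $X\setminus W$ in its interior. Over $X'$, equivariant maps to $(\bG/\bP)(\C)$ are sections of a flag bundle, and the good cosets form a locally trivial subbundle with fibers
\[
x(s)^{-1}\,\bE(\C)^{\tau_s}\,\bP/\bP.
\]
Each fiber is an open orbit of a real form of $\bG$, whose group of real points is connected because $\bG$ is simply connected. Such orbits are connected and, by Wolf's theorem \cite[Theorem 5.4]{Wol69}, simply connected. Since $X'$ has dimension $2$, the good section already given near $\partial X'$ extends to a smooth good section over $X'$.

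The complement of the big cell is a proper complex subvariety of $\bG/\bP$. After a small perturbation away from $\partial X'$, our section meets this complement only at finitely many points, transversally and along its smooth part of codimension $1$. Very near each of these points, we replace the section by a Nash section with the same $1$-jet. This change is $C^1$-small, so it preserves goodness and creates no further intersections. We add these points to $\Sigma$ and write the section as $\exp(\nu)\bP$. At each new point, $\nu$ is the composite of a Nash map with a rational map and is regular on a punctured neighborhood, as required.
\end{proof}

\begin{lem}\label{lem:SW}
Let $\nu$ and $\Sigma$ be as in Proposition \ref{prop:continuous}, and let $\delta\in\cR$ be a nonnegative function with zero set $\Sigma$. For all $N\ge0$ and $\varepsilon>0$, there is a $\Gamma_0$-equivariant rational map $\nu'\colon\wt S\dashrightarrow\fu$ that is regular over $X\setminus\Sigma$ and satisfies
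\[
|\nu'-\nu|<\varepsilon\,\delta^N\quad\text{over }X\setminus\Sigma.
\]
\end{lem}

\begin{proof}
Let $p\in\Sigma$. The ideal of denominators of the germ $\nu$ in $\cO_p$ has no real zeros near $p$ other than $p$. Using the sum of the squares of its generators, we write $\nu=n/d^2$, where $n\in\cN\otimes_\cR\cO_p$ and $d\in\cO_p$ has at most an isolated real zero.

Choose $n'\in\cN$ and $d'\in\cR$ that agree with $n$ and $d$ to high order at $p$, with $n'$ vanishing to high order at the other points of $\Sigma$. For a nonnegative $\delta_p\in\cR$ that vanishes only at $p$ and a large integer $a$, set
\[
\nu'_p=n'/(d'^2+\delta_p^a).
\]
This is regular over $X\setminus\{p\}$. By the \L ojasiewicz inequality, $|d|$ and $\delta$ are bounded below near $p$ by a power of the distance to $p$. Thus, if $a$ and the orders of agreement are large enough, then $\nu'_p-\nu=o(\delta^N)$ at $p$, and $\nu'_p=o(\delta^N)$ at the other points of $\Sigma$. Consequently,
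\[
\rho=\delta^{-N}\bigl(\nu-\textstyle\sum_p\nu'_p\bigr)
\]
extends to a continuous equivariant map on all of $\wt X$.

Over each point of $X$, the map $\rho$ agrees with some element of $\cN$. We glue finitely many such elements by a fine partition of unity on $X$, and then approximate the partition by elements of $\cR$, using the Stone--Weierstrass theorem. This gives an $n''\in\cN$ with $|n''-\rho|<\varepsilon$, and we take $\nu'=\sum_p\nu'_p+\delta^Nn''$.
\end{proof}

\begin{thm}\label{thm:reduction}
Let $G$ be an absolutely almost simple, simply connected $k$-group, let $P\subset G_K$ be a proper parabolic opposite to $\sigma(P)$, and let $L\subset G$ be the $k$-descent of $P\cap\sigma(P)$. Every locally trivial $G$-torsor $E$ is induced from a locally trivial $L$-torsor.
\end{thm}

\begin{proof}
The map $E/L\to Y=\mathrm{Res}_{K/k}(E_K/P)$ is an open immersion: geometrically, it is the inclusion of the variety of pairs of opposite parabolics. We need a $k$-point of $E/L$ whose fiber in $E$ is locally trivial. Since $E_K$ is trivial, $Y$ is $k$-rational. If $X=\emptyset$, then $k$ has no orderings and any $k$-point will do.

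Otherwise, let $\nu$ be as in Proposition \ref{prop:continuous}. Let $r(s)$ be the supremum of the radii $\le1$ of those balls around $\nu(s)$ in $\fu$ whose exponentials are good at $s$. By \S\ref{pp:good}, the function $r$ is positive and lower semicontinuous, and it is semialgebraic near the points over $\Sigma$. The \L ojasiewicz inequality near these points and compactness elsewhere give $r\ge\varepsilon\delta^N$ for some $\varepsilon>0$ and $N$.

For the corresponding $\nu'$ of Lemma \ref{lem:SW}, the element $\exp(\nu')\in G(K)$ is good at every point over $X\setminus\Sigma$. Thus, at every point of $X\setminus(D\cup\Sigma)$, the section
\[
y=x\exp(\nu')P\in Y(k)
\]
lifts to a real point of $E$. In particular, $y$ lies in $E/L$. Its fiber is an $L$-torsor that has real points above all the real points of a dense open of $S$. By the Artin--Lang theorem, this torsor has a point over every real closure of $k$.
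\end{proof}

\section{The Hasse principle}\label{sec:final}

We combine Theorem \ref{thm:reduction} with Proposition \ref{prop:levi}. The hypothesis below is empty unless $G$ has a trialitarian factor, so the result contains Theorem \ref{thm:intro}.

\begin{thm}\label{thm:main}
Let $k$ be a surface field, and let $G=\prod\mathrm{Res}_{k'/k}(G')$ be a semisimple, simply connected $k$-group, with the $G'$ absolutely almost simple. Assume that each $G'$ of trialitarian type $D_4$ is quasi-split over $k'(\sqrt{-1})$. Then the map
\[
H^1(k,G)\longrightarrow\prod_vH^1(k_v,G)
\]
is injective.
\end{thm}

\begin{proof}
By \S\ref{pp:conv}~\ref{dJHS}, twisting $G$ by a $G$-torsor does not change it over $k(\sqrt{-1})$, so it preserves the hypothesis. Hence it suffices to show that $G$ satisfies the Hasse principle. We may assume that $G$ is absolutely almost simple. By \S\ref{pp:conv}~\ref{BP} and \ref{dJHS}, we may also assume that $\sqrt{-1}\notin k$ and that $G$ is as in \S\ref{pp:J}.

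Let $P$ be as in Lemma \ref{lem:P}. By Theorem \ref{thm:reduction} and Proposition \ref{prop:levi}, the Hasse principle for $G$ follows from the one for the subgroup $H$. If $G$ has type $E_6$, $E_7$, or $D_4$, then $H$ has type $A_5$, $D_6$, or $3A_1$, and \S\ref{pp:conv}~\ref{BP} applies. If $G$ has type $E_8$, then $H$ has type $E_7$, which we have just settled.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
By twisting, it suffices to show that a locally trivial class with trivial image in $H^2(k,\mu)$ is trivial. Such a class lifts to the simply connected cover of $G$. Over each $k_v$, the lift comes from $H^1(k_v,\mu)$, which vanishes because $\mu$ has odd order. The lift is therefore trivial by Theorem \ref{thm:main}.
\end{proof}

\begin{rem}\label{rem:D4}
Let $G$ be a trialitarian group that is not quasi-split over $K$. It is still isotropic over $K$ by \cite[Theorem 2.1]{CTGP04}, so Theorem \ref{thm:reduction} applies, with $[L,L]$ of type $3A_1$. However, the remaining node of the Dynkin diagram is adjacent to the nodes of $L$, so the splitting $L=T\times L'$ used in Proposition \ref{prop:levi} is not available. We do not prove the Hasse principle for these groups.
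\end{rem}

\begin{thebibliography}{CTGP04}

\bibitem[BCR98]{BCR98} J. Bochnak, M. Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[BP98]{BP98} E. Bayer-Fluckiger and R. Parimala, \emph{Classical groups and the Hasse principle}, Ann. of Math. \textbf{147} (1998).

\bibitem[BrT84]{BrT84} F. Bruhat and J. Tits, \emph{Groupes r\'eductifs sur un corps local II}, Publ. Math. IH\'ES \textbf{60} (1984).

\bibitem[BrT87]{BrT87} F. Bruhat and J. Tits, \emph{Groupes alg\'ebriques sur un corps local III}, J. Fac. Sci. Univ. Tokyo \textbf{34} (1987).

\bibitem[BT73]{BT73} A. Borel and J. Tits, \emph{Homomorphismes ``abstraits'' de groupes alg\'ebriques simples}, Ann. of Math. \textbf{97} (1973).

\bibitem[BW21]{BW21} O. Benoist and O. Wittenberg, \emph{The tight approximation property}, J. reine angew. Math. \textbf{776} (2021).

\bibitem[\v Ces26]{Ces26} K. \v Cesnavi\v cius, \emph{Kneser--Tits over fields of cohomological dimension $\le2$}, with an appendix by A. Bouthier and F. Scavia, arXiv:2611.27803.

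\bibitem[CGR08]{CGR08} V. Chernousov, P. Gille, and Z. Reichstein, \emph{Reduction of structure for torsors over semilocal rings}, Manuscripta Math. \textbf{126} (2008).

\bibitem[Che03]{Che03} V. Chernousov, \emph{The kernel of the Rost invariant, Serre's conjecture II and the Hasse principle for quasi-split groups ${}^{3,6}D_4$, $E_6$, $E_7$}, Math. Ann. \textbf{326} (2003).

\bibitem[CT96]{CT96} J.-L. Colliot-Th\'el\`ene, \emph{Groupes lin\'eaires sur les corps de fonctions de courbes r\'eelles}, J. reine angew. Math. \textbf{474} (1996).

\bibitem[CTGP04]{CTGP04} J.-L. Colliot-Th\'el\`ene, P. Gille, and R. Parimala, \emph{Arithmetic of linear algebraic groups over $2$-dimensional geometric fields}, Duke Math. J. \textbf{121} (2004).

\bibitem[dJ04]{dJ04} A. J. de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. \textbf{123} (2004).

\bibitem[dJHS11]{dJHS11} A. J. de Jong, X. He, and J. Starr, \emph{Families of rationally simply connected varieties over surfaces and torsors for semisimple groups}, Publ. Math. IH\'ES \textbf{114} (2011).

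\bibitem[Gil01]{Gil01} P. Gille, \emph{Cohomologie galoisienne des groupes quasi-d\'eploy\'es sur des corps de dimension cohomologique $\le2$}, Compositio Math. \textbf{125} (2001).

\bibitem[Gil09]{Gil09} P. Gille, \emph{Le probl\`eme de Kneser--Tits}, S\'eminaire Bourbaki, Ast\'erisque \textbf{326} (2009).

\bibitem[GP13]{GP13} P. Gille and A. Pianzola, \emph{Torsors, reductive group schemes and extended affine Lie algebras}, Mem. Amer. Math. Soc. \textbf{226} (2013).

\bibitem[GPa23]{GPa23} P. Gille and R. Parimala, \emph{A local-global principle for twisted flag varieties}, preprint (2023).

\bibitem[HHK09]{HHK09} D. Harbater, J. Hartmann, and D. Krashen, \emph{Applications of patching to quadratic forms and central simple algebras}, Invent. Math. \textbf{178} (2009).

\bibitem[LA17]{LA17} G. Lucchini Arteche, \emph{Extensions of algebraic groups with finite quotient and nonabelian $2$-cohomology}, J. Algebra \textbf{492} (2017).

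\bibitem[PR94]{PR94} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[Pra20]{Pra20} G. Prasad, \emph{Finite group actions on reductive groups and buildings and tamely-ramified descent in Bruhat--Tits theory}, Amer. J. Math. \textbf{142} (2020).

\bibitem[Sch96]{Sch96} C. Scheiderer, \emph{Hasse principles and approximation theorems for homogeneous spaces over fields of virtual cohomological dimension one}, Invent. Math. \textbf{125} (1996).

\bibitem[Ste68]{Ste68} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. \textbf{80} (1968).

\bibitem[Tit66]{Tit66} J. Tits, \emph{Classification of algebraic semisimple groups}, Proc. Sympos. Pure Math. \textbf{9} (1966).

\bibitem[Wol69]{Wol69} J. A. Wolf, \emph{The action of a real semisimple group on a complex flag manifold I}, Bull. Amer. Math. Soc. \textbf{75} (1969).

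\end{thebibliography}

\end{document}
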